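# A Faber–Krahn criterion for two-sided heat kernel bounds of Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-\Delta+V\ge0$, where $V_+$ satisfies a scale-invariant Morrey bound. We prove that the heat kernel of $H$ has two-sided Gaussian bounds, weighted by a positive harmonic function, if and only if $H$ satisfies the Faber–Krahn inequality. No symmetry, asymptotics, smallness or structure of the singular set is assumed. The theorem holds on unbounded spaces with volume doubling and the Poincaré inequality. As consequences we obtain two-sided bounds for every distributional potential whose form is comparable to the Dirichlet integral, and explicit two-sided bounds for the $n$-body inverse-square operator up to and including critical coupling.

## 1. Introduction

When $V$ scales like the Laplacian, the heat kernel $p_t(x,y)$ of $H=-\Delta+V$ need not be Gaussian. One expects it to become Gaussian after correction by a positive solution of $Hh=0$. For an a.e. positive $w\in L^2_{\rm loc}(\mathbb R^N)$ put
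$$\hat w(x,t)=w(x)\Big(\int_{B(x,\sqrt t)}w^2\Big)^{-1/2}.$$
The expected estimate, for all $t>0$ and a.e. $x,y$, is
$$C^{-1}\hat h(x,t)\hat h(y,t)\,e^{-C|x-y|^2/t}\le p_t(x,y)\le C\,\hat h(x,t)\hat h(y,t)\,e^{-|x-y|^2/(Ct)}.\tag{G}$$
We determine when it holds.

### Earlier work

Estimates of this kind are known in the following cases.

* **Kato-type perturbations**, for which $h\asymp1$: Takeda [T] and Devyver [D].
* **The potential $\lambda|x|^{-2}$, and potentials with quadratic decay from one centre**: Zhang [Z], Liskevich–Sobol [LS], Milman–Semenov [MS], Grigor'yan–Saloff-Coste [GS] and Grigor'yan [G2].
* **Explicit Hardy potentials in bounded domains**: [FMT, BGT].
* **Radial potentials with inverse-square asymptotics at $0$ and $\infty$.** Ishige, Kabeya and Ouhabaz [IKO] prove (G) when $h^2$ is an $A_2$ weight, and the upper bound under a weaker condition.

These results rely on knowing the shape of $h$.

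Less is known for general form-bounded potentials. When the form bound is below one, Jaye, Maz'ya and Verbitsky [JMV] construct a positive solution, using reverse Hölder and doubling estimates. Frazier, Nazarov and Verbitsky [FNV] give exponential bounds for the Green function, with different constants in the upper and lower exponents.

For many-body inverse-square potentials, Felli, Ferrero and Terracini [FFT] describe stationary solutions near collisions below critical coupling. Boutiah, Kinzebulatov and Madou [BKM] prove two-sided heat kernel bounds for a related particle system with a singular drift, whose invariant weight is explicit.

### Results

Let $V\in L^1_{\rm loc}(\mathbb R^N)$ be real, and suppose that
$$Q(u)=\int|\nabla u|^2+Vu^2\ge0$$
on the space $\mathrm{Lip}_c$ of compactly supported Lipschitz functions. Define $H$ as the strong resolvent limit of $-\Delta+\max(V,-k)$ as $k\to\infty$. This limit exists, and it is the operator of the closure of $Q$ whenever $Q$ is closable [K, Theorem VIII.3.11].

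Our only size assumption is
$$\int_{B(x,r)}V_+\le Kr^{N-2}\qquad(x\in\mathbb R^N,\ r>0).\tag{M}$$
It holds, for example, whenever $\int V_+u^2\le C\int|\nabla u|^2$ for some $C$.

**Theorem 1.** *Assume $Q\ge0$ and (M). The following are equivalent.*

**(a)** *There is $\kappa>0$ such that $Q(u)\ge\kappa\,|\{u\ne0\}|^{-2/N}\|u\|_2^2$ for all nonzero $u\in\mathrm{Lip}_c$.*

**(b)** *There is a positive $h\in L^2_{\rm loc}$ such that $e^{-tH}$ has a kernel satisfying (G), and $\int p_t(\cdot,y)h(y)\,dy=h$ for all $t>0$.*

**(c)** *For some positive $w\in L^2_{\rm loc}$, the semigroup has a kernel with $p_t(x,y)\le C\,\hat w(x,t)\hat w(y,t)$ for all $t>0$.*

*In this case $h$ is the only positive invariant function, up to a constant factor. The weight $h^2$ is in $A_\infty$ and supports the Poincaré inequality. The constant in (G) depends only on $N,K,\kappa$.*

Condition (a) is a bound on first Dirichlet eigenvalues and does not involve $h$. Integrating (G) in $t$ gives matching bounds for the Green function:
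$$G(x,y)\asymp h(x)h(y)\int_{|x-y|}^\infty\Big(\int_{B(x,r)}h^2\Big)^{-1}r\,dr .$$

The first corollary is a Schrödinger analogue of Aronson's theorem for uniformly elliptic operators.

**Corollary 2.** *Let $V$ be any real distribution such that, for some $\varepsilon>0$,*
$$\varepsilon\|\nabla u\|_2^2\le\|\nabla u\|_2^2+V(u^2)\le\varepsilon^{-1}\|\nabla u\|_2^2\qquad(u\in C_c^\infty(\mathbb R^N)).$$
*Then the operator of this form satisfies (b), with a constant depending only on $N$ and $\varepsilon$.*

**Corollary 3.** *In $\mathbb R^3$, (a) and (b) hold with absolute constants for every locally integrable $V\le0$ with $Q\ge0$.*

Next we determine the $L^p$ growth of the semigroup, a question studied for particular classes in [DS, LSV].

**Corollary 4.** *Under (a) and (M), or under the hypothesis of Corollary 2, for $2\le p\le\infty$,*
$$\|e^{-tH}\|_{p\to p}\asymp\sup_{B\text{ of radius }\sqrt t}\ \frac{|B|^{-1/p}\|h\|_{L^p(B)}}{|B|^{-1/2}\|h\|_{L^2(B)}} .$$
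*The set of $p\in(1,\infty)$ with $\sup_t\|e^{-tH}\|_{p\to p}<\infty$ is an open interval.*

Finally, let $d\ge3$ and consider
$$V(x)=\sum_{i<j}\frac{a_{ij}}{|x_i-x_j|^2}\quad\text{on }(\mathbb R^d)^n,\qquad a_{ij}\in\mathbb R .$$
A *cluster* is a set $S\subset\{1,\dots,n\}$ with $|S|\ge2$. Let $\bar x_S$ be its centre of mass, and put
$$\rho_S(x)^2=\sum_{i\in S}|x_i-\bar x_S|^2,\qquad X_S=\{x\in(\mathbb R^d)^S:\bar x_S=0\},\qquad N_S=d(|S|-1).$$
Let $V_S$ be the sum of the interactions within $S$, and $Q_S$ the form of $-\Delta+V_S$ on $X_S$. If $Q\ge0$ then $Q_S\ge0$ (see §7). Let $\theta_S\ge0$ be the largest number such that $Q_S(u)\ge\theta_S^2\int u^2\rho_S^{-2}$. Define $\alpha_S$ recursively by
$$\sum_{\text{clusters }T\subset S}\alpha_T=\theta_S-\frac{N_S-2}{2}.$$

**Theorem 5.** *For all couplings with $Q\ge0$, including critical ones, (G) holds with*
$$h\asymp\prod_S\rho_S^{\alpha_S},\qquad \hat h(x,t)\asymp t^{-nd/4}\prod_S\Big(\frac{\rho_S(x)}{\rho_S(x)+\sqrt t}\Big)^{\alpha_S}.$$

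**Relation to [IKO].** For $N\ge3$ their potentials satisfy (M). Their solution $U$ behaves like $|x|^a$ at infinity, with a logarithmic factor in one case where $a=-(N-2)/2$. Their upper bound assumes $a>-N/2$. It gives (c), and therefore (b).

If $a\le-N/2$, cut $U$ off at radius $R$, and logarithmically at the origin. The Rayleigh quotient is then $o(R^{-2})$, so (a) fails. Thus their restriction is necessary, whatever weight is used.

**Scope.** Some bound on $V_+$ is needed, since $V=1$ satisfies (a) but not (b). We do not claim that (M) is necessary. Certain larger potentials, whose kernels have a different form, are treated in [CW, CKS].

**Method.** The two main new steps are the following.

1. The Faber–Krahn inequality forces $h^2\in A_\infty$, with no form bound on $V$ (Lemma 8). The idea of combining a Caccioppoli inequality with a bound on the oscillation of $\log h$ comes from [JMV].
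2. An $A_\infty$ weight whose logarithm satisfies a scale-invariant energy bound supports the Poincaré inequality (Lemma 10). The $A_\infty$ property alone is not enough, as the weight $x_1^2$ shows.

## 2. The general theorem

Let $(X,d)$ be an unbounded proper geodesic space, and $m$ a Radon measure with full support. Let $(\mathcal E,\mathcal F)$ be a strongly local Dirichlet form on $L^2(m)$ with a carré du champ, written $\mathcal E(u,v)=\int\nabla u\cdot\nabla v\,dm$.

A ball $B$ has radius $r$ unless stated otherwise, and $\langle f\rangle_B$ denotes the $m$-average of $f$ on $B$. We call $X$ a *Harnack space* if:

* **(H1)** $\mathrm{Lip}_c$ is a dense subspace of $\mathcal F$, and $|\nabla f|\le\mathrm{Lip}(f)$ on it;
* **(H2)** $m(2B)\le Cm(B)$ for all balls;
* **(H3)** $\inf_c\int_B|f-c|^2dm\le Cr^2\int_{3B}|\nabla f|^2dm$ for all balls and all Lipschitz $f$.

Examples are $\mathbb R^N$ with symmetric uniformly elliptic coefficients or with an $A_2$ weight [FKS], and complete noncompact manifolds with nonnegative Ricci curvature.

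By (H1) and the usual telescoping argument with (H3), the intrinsic distance of $\mathcal E$ lies between $d$ and $Cd$. Hence the following standard facts apply, with constants depending only on those in (H2) and (H3).

* **(F1)** [St, HK] Inequality (H3) holds for $f\in\mathcal F_{\rm loc}$, with $B$ in place of $3B$. Bounded sequences in $\mathcal F_{\rm loc}$ are precompact in $L^2_{\rm loc}$.
* **(F2)** [St] The heat kernel $q_t$ of $\mathcal E$ has total mass one and satisfies (G) with $h=1$. The scale-invariant parabolic Harnack and Hölder estimates hold. Nonnegative local subsolutions of the heat equation are locally bounded.
* **(F3)** [BGK] For some $\tau\in(0,1)$, the Dirichlet heat kernel of each ball satisfies $q^B_{\tau^2r^2}(x,y)\ge c/m(B)$ for $x,y\in\tau^2B$.
* **(F4)** (Gehring's lemma [BB].) Let $f\ge0$ and $1<p<\infty$. If $\langle f^p\rangle_B^{1/p}\le A\langle f\rangle_B$ for all balls, then $\langle f^s\rangle_B^{1/s}\le C\langle f\rangle_{2B}$ for some $s>p$. Here $s$ and $C$ also depend on $p$ and $A$.

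Define $Q$, $H$, $\hat w$, (G), (b) and (c) as before, using $\mathcal E$, $d$ and $m$. Condition (M) becomes $\langle V_+\rangle_B\le Kr^{-2}$. Condition (a) is replaced by the following: there are $\kappa,\nu>0$ such that, for every ball $B$ and nonzero $u\in\mathrm{Lip}_c$ supported in $B$,
$$Q(u)\ge\frac{\kappa}{r^2}\Big(\frac{m(B)}{m(u\ne0)}\Big)^{\nu}\|u\|_2^2 .\tag{FK}$$

**Theorem 6.** *On a Harnack space, let $V\in L^1_{\rm loc}$ satisfy $Q\ge0$ and (M). Then (FK), (b) and (c) are equivalent, with quantitative dependence of the constants. When they hold, $h$ is unique up to a factor, the measure $\mu=h^2m$ satisfies (H2) and (H3), and*
$$\langle h^2\rangle_B\asymp\exp\langle\log h^2\rangle_B\quad\text{for all balls}.\tag{1}$$

The case $V=0$ shows that $\mathcal E$ satisfies (FK). So (b) holds whenever (M) holds and $Q\ge\varepsilon\mathcal E$ for some $\varepsilon>0$.

For $B=B(x,r)$ let $\varphi_B=\min\{1,(2-d(x,\cdot)/r)_+\}$. We use (M) only through its consequence
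$$Q(\varphi_B)\le K'r^{-2}m(B).\tag{U}$$

## 3. Potentials bounded below

In this section $V\in L^1_{\rm loc}$ satisfies $V\ge-k$, (FK) and (U). The constants $C,c$ depend only on $X,\kappa,\nu,K'$, and **not on $k$**.

The form $Q$ is closed on $\mathcal D=\mathcal F\cap L^2(V_+m)$, and bounded compactly supported elements are dense in $\mathcal D$. By (H1), truncation and a cutoff, each such element is the limit, in $\mathcal F$ and a.e., of uniformly bounded Lipschitz functions with a common compact support. Thus $\mathrm{Lip}_c$ is dense in $\mathcal D$, and $Q\ge0$ on $\mathcal D$.

Inequality (FK) extends to nonnegative $u\in\mathcal D$ with compact support in $B$. To see this, take $u_j\in\mathrm{Lip}_c$ supported in $B$ with $u_j\to u$ in $\mathcal D$, and put $w_j=(u_j-\delta)_+$. Then
$$\limsup_j m(w_j\ne0)\le m(u\neq0),\qquad Q(w_j)+k\|w_j\|_2^2\le Q(u_j)+k\|u_j\|_2^2 .$$
Apply (FK) to $w_j$, let $j\to\infty$, and then let $\delta\to0$.

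Let $\mathcal D_{\rm loc}$ consist of the functions $h$ with $\varphi h\in\mathcal D$ for all $\varphi\in\mathrm{Lip}_c$. For such $h$ and $\varphi$, the product rule gives
$$Q(\varphi h)=Q(h,\varphi^2h)+\int h^2|\nabla\varphi|^2dm.\tag{2}$$

For $\epsilon\ge0$, call $h\in\mathcal D_{\rm loc}$ an *$\epsilon$-supersolution* if $h\ge0$, $h\not\equiv0$, and
$$Q(h,u)+\epsilon\int hu\,dm\ge0$$
for all compactly supported $0\le u\in\mathcal D$. It is a *solution* in an open set if equality holds for $u$ supported there.

**Lemma 7.** *An $\epsilon$-supersolution $h$ is positive a.e., $\log h\in\mathcal F_{\rm loc}$, and*
$$\langle|\nabla\log h|^2\rangle_B\le C(r^{-2}+\epsilon).\tag{3}$$

*Proof.* We follow Moser. Put $\varphi=\varphi_B$ and $v_\delta=\log(h+\delta)$. Testing with $\varphi^2/(h+\delta)$ and using Young's inequality gives
$$\int\varphi^2|\nabla v_\delta|^2dm\le4\mathcal E(\varphi)+2\int(V+\epsilon)\varphi^2\frac h{h+\delta}\,dm .$$
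The right side is bounded as $\delta\to0$. By (F1), so is $\iint_{B\times B}|v_\delta(x)-v_\delta(y)|^2$. By Fatou's lemma, $h$ is either a.e. positive or a.e. zero on $B$. Taking large balls shows that $h>0$ a.e.

The functions $v_\delta$ therefore have an a.e. finite limit, so they are bounded in $\mathcal F_{\rm loc}$. Let $\delta\to0$, and use dominated convergence and (U). ∎

Put $g(B)=\exp\langle\log h\rangle_B$. If $\epsilon r^2\le100$, then (3) and (F1) give
$$\big\langle|\log(h/g(B))|^2\big\rangle_B\le C.\tag{4}$$
By (H2), it follows that
$$g(B')\asymp g(B)\quad\text{whenever $B'\subset B$ has radius at least }r/10.\tag{5}$$

**Lemma 8.** *Let $B_0=B(x_0,R)$ and $\epsilon\le R^{-2}$. If an $\epsilon$-supersolution $h$ is a solution in $4B_0$, then*
$$g(B_0)^2\le\langle h^2\rangle_{B_0}\le Cg(B_0)^2 .$$

*Proof.* The first inequality is Jensen's. For the second, let
$$\mathcal B=\{B(x,r):d(x,x_0)+4r\le4R\}.$$

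*Step 1.* Suppose $2B\in\mathcal B$. For $L>1$ put
$$\lambda=Lg(2B),\qquad \varphi=\varphi_B,\qquad u=\varphi(h-\lambda).$$
By locality, $Q(u)=Q(u_+)+Q(u_-)$. Since $Q\ge0$, (2) and (U) give
$$Q(u_+)\le Q(u)\le2Q(\varphi h)+2\lambda^2Q(\varphi)\le\frac C{r^2}\Big(\int_{2B}h^2dm+\lambda^2m(B)\Big).$$
By (4) and Chebyshev's inequality, $m(u_+\ne0)\le C(\log L)^{-2}m(2B)$. Applying (FK) in $3B$ yields
$$\int_B(h-\lambda)_+^2dm\le C(\log L)^{-2\nu}\Big(\int_{2B}h^2dm+\lambda^2m(B)\Big).$$
Given $\eta>0$, we may therefore choose $L$ so that
$$\int_Bh^2dm\le\eta\int_{2B}h^2dm+C_\eta\,g(2B)^2m(B).\tag{6}$$

*Step 2.* We absorb the first term by a standard covering argument. Let $B(x,r)\in\mathcal B$, and double its radius until it lies in $[5R,10R)$. The resulting ball contains $B_0$, so (5) gives
$$g(B(x,r))^2\le C(R/r)^ag(B_0)^2$$
for a fixed $a>0$. Define
$$S=\sup_{B(x,r)\in\mathcal B}(r/R)^a\int_{B(x,r)}h^2dm<\infty.$$

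Each $B(x,r)\in\mathcal B$ is covered by a bounded number $n_0$ of balls $B(y,r/4)$ with $y\in B(x,r)$. The doubled balls $B(y,r/2)$ belong to $\mathcal B$. Summing (6) over the cover gives
$$S\le n_02^a\eta S+C'_\eta\,g(B_0)^2m(B_0).$$
Take $\eta=1/(n_02^{a+1})$. Since $B_0\in\mathcal B$, the lemma follows. ∎

**Lemma 9.** *There is a positive $h\in\mathcal D_{\rm loc}$ with $Q(h,u)=0$ for every compactly supported $u\in\mathcal D$.*

*Proof.* Fix $o\in X$. Choose nonzero $0\le f_j\in L^2$ vanishing on $B(o,4j)$, and set $h_j=(H+j^{-2})^{-1}f_j$. This is a $j^{-2}$-supersolution, and it is a solution in $B(o,4j)$. Normalize it so that $\langle\log h_j\rangle_{B(o,1)}=0$.

By Lemma 8 and (5), $\int_{B(o,R)}h_j^2\le C_R$ for $j\ge R\ge1$. By (2) and $V\ge-k$, the sequence $\varphi h_j$ is bounded in $\mathcal D$ for each $\varphi\in\mathrm{Lip}_c$. A subsequence thus converges locally weakly to a global solution $h\ge0$.

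Jensen's inequality gives $\langle h_j\rangle_{B(o,1)}\ge1$, so $h\not\equiv0$. By Lemma 7, $h>0$ a.e. ∎

Fix this $h$ and put $\mu=h^2m$. Now (3)–(5) hold for all balls with $\epsilon=0$, and Lemma 8 gives
$$\mu(B)\asymp g(B)^2m(B).\tag{7}$$
By (5), $\mu$ is doubling.

**Lemma 10.** *The measure $\mu$ satisfies the Poincaré inequality (H3).*

*Proof.* Let $f$ be Lipschitz, and put $E(B)^2=\mu(B)^{-1}\int_B|\nabla f|^2d\mu$.

*Step 1: an inequality of De Giorgi type.* Suppose $a<b$, and that each of the sets $B\cap\{f\le a\}$ and $B\cap\{f\ge b\}$ has $m$-measure at least $\delta m(B)$. We claim that
$$b-a\le C_\delta\,rE(B).\tag{8}$$
For $L>0$ define
$$F=\min\Big\{1,\frac{(f-a)_+}{b-a}\Big\},\qquad v=\log\frac h{g(B)},\qquad\chi=\min\{1,(2+v/L)_+\}.$$
Then $\chi=1$ on $\{v\ge-L\}$. Also $\chi\le e^{2L}h/g(B)$ and $|\nabla\chi|\le|\nabla v|/L$.

By (4), $m(B\cap\{v<-L\})\le\delta m(B)/2$ when $L$ is large in terms of $\delta$. So $F\chi$ vanishes on a proportion at least $\delta$ of $B$, and equals $1$ on a proportion at least $\delta/2$. Its variance on $B$ is therefore at least $\delta^2/2$.

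Apply the unweighted Poincaré inequality (F1), and then (3) and (7):
$$\frac{\delta^2}2\le Cr^2\big\langle\chi^2|\nabla F|^2+|\nabla\chi|^2\big\rangle_B\le Ce^{4L}\frac{r^2E(B)^2}{(b-a)^2}+\frac C{L^2}.$$
Choosing $L$ so that also $C/L^2\le\delta^2/4$ proves (8).

*Step 2: summation over scales.* Let $M(B)$ be a median of $f$ on $B$ with respect to $m$. If $B'\subset B$ has radius at least $r/2$, then (8) and (H2) give
$$|M(B')-M(B)|\le CrE(B).$$

Fix $B$. For $x\in B$ and $i\ge0$ put $B_i(x)=B(x,2^{1-i}r)$. Then $B\subset B_0(x)\subset3B$, and $M(B_i(x))\to f(x)$ by continuity. Hence
$$|f(x)-M(B)|\le Cr\sum_{i\ge0}2^{-i}E(B_i(x)).$$
Since $\mu$ is doubling, $\mu(B_i(x))\asymp\mu(B_i(y))$ for $y\in B_i(x)$. Fubini's theorem then gives
$$\int_BE(B_i(x))^2d\mu(x)\le C\int_{3B}|\nabla f|^2d\mu,$$
uniformly in $i$. Minkowski's inequality in $L^2(B,\mu)$ completes the proof. ∎

**Proposition 11.** *The form $f\mapsto Q(hf)$, with domain $h^{-1}\mathcal D\subset L^2(\mu)$, is the closure of $\int|\nabla f|^2d\mu$ on $\mathrm{Lip}_c$. It makes $(X,d,\mu)$ a Harnack space. If $q_t$ is its heat kernel, then*
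$$p_t(x,y)=h(x)h(y)q_t(x,y).$$
*In particular (b) holds, with a constant independent of $k$.*

*Proof.* By (2), $Q(hf)=\int|\nabla f|^2d\mu$ for $f\in\mathrm{Lip}_c$. We must show that the closure $\mathcal D_0$ of $h\,\mathrm{Lip}_c$ in $\mathcal D$ is all of $\mathcal D$.

We have $\mathcal E(h,u)\le k\int hu\,dm$ for $0\le u\in\mathrm{Lip}_c$. Thus $e^{-kt}h$ is a subsolution of the heat equation, and $h$ is locally bounded by (F2). We use this fact only qualitatively.

Let $f\in\mathcal F$ be bounded with compact support. Take uniformly bounded $f_j\in\mathrm{Lip}_c$ with a common compact support, converging to $f$ in $\mathcal F$ and a.e. Since
$$|\nabla(h(f_j-f))|\le h|\nabla(f_j-f)|+|f_j-f||\nabla h|,$$
dominated convergence gives $hf_j\to hf$ in $\mathcal D$. So $hf\in\mathcal D_0$.

Now take $f=u/(h+\delta)$ with $u\in\mathrm{Lip}_c$. Then $u-hf=\delta u/(h+\delta)$, and
$$|\nabla(u-hf)|\le\frac\delta{h+\delta}\big(|\nabla u|+|u||\nabla\log h|\big).$$
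By Lemma 7 and dominated convergence, $u-hf\to0$ in $\mathcal D$ as $\delta\to0$. Hence $\mathcal D_0=\mathcal D$.

The transformed form is thus the closure of a Markovian, strongly local form on $\mathrm{Lip}_c$, and it satisfies (H1). Conditions (H2) and (H3) were proved above. The map $f\mapsto hf$ is unitary from $L^2(\mu)$ to $L^2(m)$, which gives the formula for $p_t$. Now apply (F2). ∎

## 4. General potentials: (FK) implies (b)

**Lemma 12.** *Let $V_k$ be potentials, each bounded below, that satisfy (FK) and (U) with common constants. Suppose their operators $H_k$ converge to a self-adjoint operator $H$ in the strong resolvent sense. Then $H$ satisfies (b) and the final assertions of Theorem 6. The normalized solutions $h_k$ converge to $h$ in $L^2_{\rm loc}$.*

*Proof.* Normalize by $\langle\log h_k\rangle_{B(o,1)}=0$. By (3)–(5), the functions $\log h_k$ are bounded in $\mathcal F_{\rm loc}$. By (F1), a subsequence converges a.e. and in $L^2_{\rm loc}$ to a function $\log h$.

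Lemma 8 and Jensen's inequality give $\langle h_k^2\rangle_B\le C\langle h_k\rangle_B^2$. By (F4), the $h_k$ are bounded in $L^s_{\rm loc}$ for some $s>2$. Hence $h_k\to h$ in $L^2_{\rm loc}$. Properties (1), (H2) and (H3) pass to the limit.

By (F2), the transformed kernels $q^k_t(x,y)$ are locally bounded and equicontinuous on $(0,\infty)\times X^2$. A further subsequence converges locally uniformly to a kernel $q_t$. Since $e^{-tH_k}\to e^{-tH}$ strongly, the kernel of $e^{-tH}$ is $h(x)h(y)q_t(x,y)$, and (G) holds. The uniform Gaussian tails give $\int q_t(x,y)d\mu(y)=1$, so $h$ is invariant.

For uniqueness, let $\tilde h$ be another positive, a.e. finite invariant function. Put
$$f=\tilde h/h-\operatorname{ess\,inf}(\tilde h/h).$$
Then $f\ge0$ is invariant under $q_t$. The Gaussian bounds and doubling give constants $A,C$ such that
$$q_t(x,y)\le Cq_{At}(x',y)\quad\text{whenever }d(x,x')\le\sqrt t.$$
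Integrating against $f\,d\mu$, for large integers $t$, shows that $f(x)\le Cf(x')$ for a.e. $x,x'$. Since $\operatorname{ess\,inf}f=0$, we get $f=0$. Uniqueness also shows that the whole sequence $h_k$ converges. ∎

If $V$ satisfies (M) and (FK), then $V_k=\max(V,-k)$ satisfies both with the same constants. Lemma 12 therefore proves (FK) ⇒ (b). In $\mathbb R^N$, the convergence $h_k\to h$ also shows that $-\Delta h+Vh=0$ in distributions on any open set where $V\in L^2_{\rm loc}$.

**Remark (finite time).** Suppose (FK) holds, but (M) is known only for $r\le1$. By covering, (M) then holds up to any fixed radius. Each estimate in §3 uses only balls of comparable or smaller size. So (H2) and (H3) hold for $\mu$ up to any fixed radius, uniformly in the centre.

The local version of (F2) (see [HS]) and the same limit then give (G) for $0<t\le1$. This applies to $V+c$ when $V_+$ satisfies the local form of (M) and $V_-\le\beta(-\Delta)+c$ as forms, with $\beta<1$.

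## 5. The converse

Clearly (b) implies (c). Assume (c), and put $\sigma=w^2m$. We first show that $w^2$ is an $A_\infty$ weight, and then use an argument of Grigor'yan [G1].

Apply the spectral theorem and Jensen's inequality to the truncated operators, and pass to the limit. For nonzero $u\in\mathrm{Lip}_c$ this gives
$$\|u\|_2^2\exp\Big(-\frac{tQ(u)}{\|u\|_2^2}\Big)\le(e^{-tH}u,u)\le C\Big(\int|u|\,\hat w(\cdot,t)\,dm\Big)^2.\tag{9}$$

Take $u=\varphi_{B/2}$ and $t=9r^2$. By (U), the left side is at least $cm(B)$. Since $B(x,3r)\supset2B$ for $x\in B$, we obtain
$$\sigma(2B)\le\frac C{m(B)}\Big(\int_Bw\,dm\Big)^2\le C\sigma(B).$$
So $\sigma$ is doubling and $\langle w^2\rangle_B\le C\langle w\rangle_B^2$. By (F4) and Hölder's inequality, there is $\delta>0$ such that
$$\frac{\sigma(\Omega)}{\sigma(B)}\le C\Big(\frac{m(\Omega)}{m(B)}\Big)^\delta\qquad(\Omega\subset B).$$

Since $X$ is connected and unbounded, $\sigma$ is also reverse doubling. Thus there are $0<D'\le D$ with
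$$\sigma(B(x,sr))\ge c\min(s^D,s^{D'})\,\sigma(B)\qquad(x\in B,\ s>0).$$

Let $u$ be supported in $B$, and put $\vartheta=m(u\ne0)/m(B)\le1$. Using (9) with $t=s^2r^2$ and the Cauchy–Schwarz inequality,
$$\exp\Big(-\frac{s^2r^2Q(u)}{\|u\|_2^2}\Big)\le C\vartheta^\delta\max(s^{-D},s^{-D'}).$$
Choose $s=A\vartheta^{\delta/D}$ with $A\geq1$. The right side is at most $CA^{-D'}$, which is below $e^{-1}$ for large $A$. This is (FK) with $\nu=2\delta/D$, and Theorem 6 is proved. ∎

**Proof of Theorem 1.** Condition (a) implies (FK) with $\nu=2/N$. For the converse we use the IMS localization formula: if $\sum\chi_i^2=1$, then
$$Q(u)=\sum_iQ(\chi_iu)-\int u^2\sum_i|\nabla\chi_i|^2 .\tag{10}$$
Choose $\chi_i$ supported in balls of radius $R$, with $\sum|\nabla\chi_i|^2\le CR^{-2}$. With $\Omega=\{u\ne0\}$, (FK) gives
$$Q(u)\ge R^{-2}\big(c(R^N/|\Omega|)^\nu-C\big)\|u\|_2^2 .$$
Taking $R$ to be a large multiple of $|\Omega|^{1/N}$ gives (a). Finally, (1) is the $A_\infty$ condition. ∎

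## 6. Proofs of the corollaries

**Corollary 2.** Let $Q$ denote the given form, which is closed on $H^1$. Let $\zeta_k$ be mollifiers that are squares of test functions, and set $V_k=V*\zeta_k$. By hypothesis each $V_k$ is bounded. Its form is
$$Q_k(u)=\int Q(u(\cdot+z))\,\zeta_k(z)\,dz .$$
Thus $Q_k$ obeys the same two inequalities as $Q$. These give (U) and, by the classical Faber–Krahn inequality, (FK), uniformly in $k$.

The operators $H_k+1:H^1\to H^{-1}$ are averages of translates of $H+1$, so they converge strongly to $H+1$. Their inverses are uniformly bounded, and hence also converge strongly. Apply Lemma 12. ∎

**Corollary 3.** Let $V_k=\max(V,-k)$. By the Allegretto–Piepenbrink theorem, there is a positive $C^1$ solution of $-\Delta h+V_kh=0$. It is superharmonic, so $h=c+\int|\cdot-y|^{-1}d\sigma(y)$ with $c\ge0$ and $\sigma\ge0$.

In $\mathbb R^3$, each function $f=|\cdot-y|^{-1}$ satisfies $\langle f^2\rangle_B^{1/2}\le C\inf_Bf$. By Minkowski's inequality, so does $h$. Thus $h^2$ is an $A_1$ weight with an absolute constant.

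By [FKS] and (F2), $V_k$ satisfies (c) with an absolute constant. By §5 it satisfies (a) with an absolute constant. Let $k\to\infty$ and apply Theorem 1. ∎

**Corollary 4.** Let $A$ be the supremum in the statement. For a ball $B$ of radius $\sqrt t$, (G) and (1) give $e^{-tH}1_B\ge ch/\langle h^2\rangle_B^{1/2}$ on $B$. This proves the lower bound.

For the upper bound, cover $\mathbb R^N$ by balls $B_i$, $i\in\mathbb Z^N$, of radius $\sqrt t$ centred at $i\sqrt{t/N}$. Since $p'\le2$,
$$\|1_{B_i}e^{-tH}1_{B_j}\|_{p\to p}\le Ce^{-c|i-j|^2}\frac{\|h\|_{L^p(B_i)}\|h\|_{L^{p'}(B_j)}}{\|h\|_{L^2(B_i)}\|h\|_{L^2(B_j)}}\le CAe^{-c|i-j|^2}.$$
Sum these bounds using Young's inequality on $\mathbb Z^N$.

Thus, for $2<p<\infty$, uniform boundedness on $L^p$ is equivalent to a reverse Hölder inequality for $h^2$ with exponent $p/2$. By (F4) and doubling, it persists for slightly larger $p$. For $p=2$, apply (F4) to $h$, using (1). Duality and interpolation finish the proof. ∎

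## 7. The many-body problem

We first show that the local behaviour of $h$ depends only on the local singularities of $V$.

**Lemma 13.** *Let $V$ and $V'$ satisfy (M) and (FK), with invariant functions $h$ and $h'$. If $|V-V'|\le A$ on a ball $B$, then $h\asymp h'$ on a smaller concentric ball.*

*Proof.* The truncations at level $-k$ also differ by at most $A$ on $B$. Hence their Dirichlet heat kernels on $B$ satisfy
$$p_t^{k,B}\le e^{At}(p')_t^{k,B}\le e^{At}(p')_t^k .$$
By Proposition 11, we may apply (F3) to the left side and (G) to the right side, at $t=\tau^2r^2$. The weighted volumes of fixed balls converge to positive limits. So
$$h_k(x)h_k(y)\le Ch_k'(x)h_k'(y)\quad\text{for a.e. }x,y\in\tau^2B,$$
with $C$ and $\tau$ independent of $k$. Let $k\to\infty$, and then exchange $V$ and $V'$. ∎

**Proof of Theorem 5.**

*Preliminaries.* Since $d\ge3$, all the potentials below satisfy (M). Their forms are continuous on $H^1$ by Hardy's inequality, and test functions supported away from collisions are dense in $H^1$. When nonnegative, these forms are therefore closable, and our operators are the Friedrichs extensions.

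To see that $Q_S\ge0$, translate a test function so that the particles outside $S$ move far from $S$ and from each other. In the limit only $V_S$ remains. Then spread the test function out in the directions orthogonal to $X_S$.

We prove by induction on $|S|$ that $Q_S$ satisfies (a), and that its invariant function satisfies
$$h_S\asymp\prod_{T\subset S}\rho_T^{\alpha_T}.\tag{11}$$
Write $N=N_S$. On $X_S$ we have $|x|=\rho_S(x)$.

*Step 1: local models.* Let $z\in X_S$ with $|z|=1$. Let $\pi$ be the partition of $S$ into groups of particles having the same position in $z$. It has at least two blocks.

Put $V_\pi=\sum_{T\in\pi}V_T$, with $V_T=0$ and $h_T=1$ for singletons. The semigroup of $-\Delta+V_\pi$ on $X_S$ is the tensor product of the semigroups of the blocks and a free heat semigroup. By induction and doubling, it satisfies (b) with $h_\pi=\prod_{T\in\pi}h_T$. By Theorem 1 it satisfies (a). When $|S|=2$ we have $V_\pi=0$, so no induction hypothesis is needed.

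In a conical neighbourhood of $z$ we have $|V_S-V_\pi|\le C|x|^{-2}$. Cover the unit sphere by finitely many such cones, and use (10) with cutoffs homogeneous of degree zero. This gives
$$Q_S(u)\ge c\,|\{u\ne0\}|^{-2/N}\|u\|_2^2-C\int\frac{u^2}{|x|^2}\tag{12}$$
for $u\in\mathrm{Lip}_c$ vanishing near $0$. Since $N\geq3$, it suffices to prove (a) for such $u$.

*Step 2: proof of (a).* By scaling, assume $|\{u\ne0\}|=1$. Fix $R$ with $C/R^2\le c/2$, for the constants in (12). Take $\chi_1^2+\chi_2^2=1$, with $\chi_2=0$ for $|x|\le R$ and $\chi_2=1$ for $|x|\ge2R$. Apply (10), use $Q_S(\chi_1u)\ge0$, and apply (12) to $\chi_2u$:
$$Q_S(u)\ge\frac c2\|u\|_2^2-C'\int_{|x|<2R}u^2.\tag{13}$$

To control the last term we use the substitution of Brezis and Vázquez [BV]. Write $u(r\omega)=r^{-(N-2)/2}v(r,\omega)$, and let $\|\cdot\|$ be the $L^2$ norm on the unit sphere. Then $\|u\|_2^2=\int\|v(r)\|^2r\,dr$ and
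$$Q_S(u)=\int_0^\infty\big(\|\partial_rv\|^2+r^{-2}\mathfrak a(v(r))\big)r\,dr,$$
where
$$\mathfrak a(\psi)=\int_{\mathbb S^{N-1}}|\nabla\psi|^2+\Big(V_S+\frac{(N-2)^2}4\Big)\psi^2 .$$

Testing $Q_S\ge0$ with $v=f(r)\psi(\omega)$, where $f$ varies slowly in $\log r$, shows that $\mathfrak a\ge0$. Hence, by Cauchy–Schwarz,
$$\|v(r)\|^2\le2\|v(s)\|^2+2|\log(s/r)|\,Q_S(u).$$
Integrate over $r<2R$ against $r\,dr$, and average over $s<R'$ against $s\,ds$:
$$\int_{|x|<2R}u^2\le8(R/R')^2\|u\|_2^2+C(R,R')\,Q_S(u).$$
For large $R'$, this and (13) give $Q_S(u)\ge c'\|u\|_2^2$. So (a) holds, and Theorem 1 provides $h=h_S$.

*Step 3: homogeneity.* Away from collisions, $h$ is a smooth positive solution. The operator is scale invariant, so by uniqueness $h$ is homogeneous of some degree $\gamma$. Put $\beta=\gamma+(N-2)/2$. We show that $\beta=\theta_S$, using the sharp one-dimensional Hardy inequality
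$$\int_0^\infty|f'|^2r^{2\beta+1}dr\ge\beta^2\int_0^\infty f^2r^{2\beta-1}dr\qquad(f\in C_c^\infty(0,\infty)).$$

For test functions $f$ supported away from collisions, it gives
$$Q_S(hf)=\int h^2|\nabla f|^2\ge\beta^2\int h^2f^2|x|^{-2}.$$
By density, $\theta_S\ge|\beta|$.

Conversely, let $h_k$ be the solutions for the truncated potentials. For $f\in\mathrm{Lip}_c$, the definition of $\theta_S$ and (2) give
$$\theta_S^2\int h_k^2f^2|x|^{-2}\le\int h_k^2|\nabla f|^2 .$$
By Lemma 12 and Fatou's lemma, the same holds with $h$ in place of $h_k$. Taking $f$ radial gives $\theta_S\le|\beta|$. If $\theta_S>0$, taking $f=1$ near $0$ shows that $\int_0^1r^{2\beta-1}dr<\infty$, so $\beta>0$. In all cases $\beta=\theta_S$.

*Step 4: the product formula.* Near a unit vector $z$, the difference $V_S-V_\pi$ is bounded. By Lemma 13, $h_S\asymp h_\pi$ near $z$. Also $\rho_T\asymp1$ near $z$ for every cluster $T\subset S$ not contained in a block of $\pi$. So the induction hypothesis gives (11) near $z$.

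By compactness, (11) holds near the unit sphere. By Step 3 and the definition of $\alpha_S$, both sides are homogeneous of the same degree. Thus (11) holds on all of $X_S$, which completes the induction.

Take $S=\{1,\dots,n\}$ and restore the free motion of the centre of mass. This gives (G) with $h\asymp\prod_S\rho_S^{\alpha_S}$. Each $\rho_S$ is the distance to a linear subspace, so
$$\langle\log\rho_S\rangle_{B(x,r)}=\log(\rho_S(x)+r)+O(1).$$
By (1), $\langle h^2\rangle_{B(x,r)}\asymp\prod_S(\rho_S(x)+r)^{2\alpha_S}$. The formula for $\hat h$ follows. ∎
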